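# Non-uniqueness and instability of the steady flow of a viscous incompressible fluid past a 3D rigid body

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the stationary Navier–Stokes equations outside a rigid body in $\mathbb R^3$, with the no-slip condition, a uniform velocity at infinity and no external force. For every $N$ and every small enough viscosity, we construct a smooth body, diffeomorphic to a ball, which admits $N$ steady flows with different drags and $N-1$ further steady flows that are linearly unstable. The multiplicity is first obtained for a porous medium, by transporting the flow to a reference configuration and computing the sensitivity of its streamlines. The adjoint method makes these flows nondegenerate, and the implicit function theorem carries them over to a rigid body.

## 1. Introduction

A rigid body held in a uniform stream of viscous liquid is the simplest system in which a solid and a fluid interact. Mathematically, its steady states solve the stationary Navier–Stokes equations in an exterior domain, and the only data are the viscosity and the shape of the body.

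In this paper we ask whether these data determine the flow. Our goal is to prove that they do not, that they do not determine the drag either, and that a steady flow past a body can be linearly unstable.

The *existence* of a solution for every viscosity goes back to Leray [18]. Finn [9] introduced the physically reasonable solutions, which have the expected wake, and Babenko [2] proved that Leray's solutions belong to this class. A full account is given in [13, Chapter X].

*Uniqueness* is known for small Reynolds numbers [13, Theorem X.7.3]. For large ones, computations indicate that it fails, together with stability [20, 5], but the rigorous results are generic or conditional. Galdi [12] showed that the number of solutions is finite for generic body forces. Bonheure, Galdi and Gazzola [4] gave conditions for steady bifurcation past a spring-mounted body, in terms of spectral hypotheses on the linearized operator. The proved examples of non-uniqueness concern other problems. They use moving walls or body forces [25, 26], noncompact boundaries [16], or forced solutions of low regularity [11]. We know of no earlier proof of non-uniqueness or of instability for the uniform flow past a body, whatever its shape.

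Our use of an adjoint state and of the implicit function theorem in Sections 4 and 5 draws on the shape sensitivity analysis of Calisti, Lucardesi and Scheid [6]. They couple Eulerian and Lagrangian unknowns by pulling the fluid back through an unknown map $T=\mathrm{id}+\text{displacement}$, and they find the displacement as a fixed point. The implicit function theorem and adjoint states are then used in spaces that do not depend on the shape. Since their load enters through $f\circ T$, their contraction argument needs $f$ to be small with one extra derivative.

Our porous problem has a similar coupling, but that smallness fails. The map $T$ follows the streamlines, and the load is the friction of two porous screens, of amplitude $\delta$ and mesh $\delta^2$. The fine wakes of the first screen are carried by $T$ to the second one. Their position relative to its bars changes the mean force by an amount of order $\delta^2$. This moves the streamlines by a distance of order $\delta^2$, which is comparable to the mesh. We design the screens so that this loop has $N$ fixed points.

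Several classical ideas are also used. These are the linear theory of screens [23], the maximum principles for the axisymmetric vorticity [24] and for the head pressure [14], an elliptic equation for the direction of the flow (compare [15]), genericity through Sard's theorem [10], and the approximation of Brinkman's law by small spheres [1, 7].

Section 2 presents the problem, the main theorem and a formulation in a fixed domain. Section 3 proves multiplicity for the porous problem. Section 4 applies the adjoint method, and Section 5 constructs the body. Two functional lemmas are proved in the Appendix.

## 2. Steady flow past a rigid body and through a porous medium

### 2.1. Notations

We write $z=(x,y)\in\mathbb R\times\mathbb R^2$, $r=|y|$, $e=(1,0,0)$, $e_r=(0,y/r)$ and $e_\perp=e\times e_r$. The norm of $L^q(\mathbb R^3)$ is $\|\cdot\|_q$, and
$$X=L^4\cap L^5,\qquad Y=L^2\cap L^{5/2},\qquad W=L^2\cap L^{10/3}.$$
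The space $\mathcal V(U)$ consists of the smooth divergence-free fields with compact support in $U$. The completion of $\mathcal V(\mathbb R^3)$ for $\|\nabla\cdot\|_2$ is $\mathcal D\subset L^6$.

The group $G=O(2)$ acts on $y$, and $G_k$ is its dihedral subgroup of order $2k$. The corresponding spaces of equivariant vector fields are $X_G\subset X_k\subset X$. *Axisymmetric* means $G$-equivariant, so an axisymmetric field has the form $u_1e+u_re_r$.

A *body* is the closure $K$ of a bounded smooth domain with connected complement. The closure of $\mathcal V(\mathbb R^3\setminus K)$ in $\mathcal D$ consists of the fields vanishing on $K$ [13, Section III.5].

### 2.2. The exterior problem

Given a body $K$ and a viscosity $\nu>0$, we consider
$$\left\{\begin{aligned}-\nu\Delta u+u\cdot\nabla u+\nabla p&=0,\quad \operatorname{div}u=0&&\text{in }\mathbb R^3\setminus K,\\ u&=0&&\text{on }\partial K,\\ u&\to e&&\text{at infinity.}\end{aligned}\right.\tag{1}$$
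We extend $u$ by zero in $K$, and consider weak solutions with $u-e\in\mathcal D\cap L^4$. They are smooth up to $\partial K$ and physically reasonable [13, Chapter X]. The *drag* is the component along $e$ of the force exerted on $K$. We call $u$ *linearly unstable* if there are $\sigma>0$ and a nonzero $w\in H^1_0(\mathbb R^3\setminus K)$ such that
$$\sigma w-\nu\Delta w+u\cdot\nabla w+w\cdot\nabla u+\nabla\pi=0,\qquad\operatorname{div}w=0.\tag{2}$$

**Theorem 1.** *For every $N\ge2$ there is $\nu_N>0$ with the following property. For each $\nu\in(0,\nu_N]$, the unit ball contains a body $K$, diffeomorphic to a closed ball, for which (1) has at least $2N-1$ solutions. Among them, $N$ have pairwise different drags, and the other $N-1$ are linearly unstable.*

**Remark 1.** In the model of [4], an equilibrium consists of a solution of (1) and a spring elongation proportional to the force. Our body therefore has at least $N$ equilibrium positions in that model.

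The body depends on $N$ and $\nu$ and has a fine structure. We claim nothing about a prescribed shape such as the sphere, or about the stability of the first $N$ flows.

A *friction coefficient* is a function $m\in C_c^\infty(\mathbb R^3)$ with $m\ge0$. The associated porous problem is
$$-\nu\Delta u+u\cdot\nabla u+\nabla p+mu=0,\quad\operatorname{div}u=0\ \text{ in }\mathbb R^3,\qquad u-e\in\mathcal D\cap L^4.\tag{3}$$

### 2.3. Fixed domain formulation

Fix $\nu$ and an open ball $B$ centred at the origin. A *medium* $M$ is either a body $K\subset B$, in which case $m=0$, or a friction coefficient supported in $B$, in which case $K=\emptyset$.

Let $F\in L^2$ be a matrix field, and let $\sigma\ge0$ and $c\in\{0,1\}$ satisfy $c\sigma=0$. We look for $w\in\mathcal D$, with $\sigma w\in L^2$ and $w=-ce$ on $K$, such that
$$\int\nu\nabla w:\nabla\varphi+\big(\sigma w+\partial_xw+m(w+ce)\big)\cdot\varphi=\int F:\nabla\varphi\qquad\forall\varphi\in\mathcal V(\mathbb R^3\setminus K).\tag{4}$$

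**Lemma 1.** *Let $\sigma$ and $\sigma_n$ range in a bounded interval.*

*(i) Problem (4) has a unique solution $w=cv_M+S^\sigma_MF$, and $\|\nabla w\|_2+\|w\|_X\le C(c+\|F\|_2)$ with $C$ independent of $M$. If $c=0$, one may take $\varphi=w$ in (4).*

*(ii) Let $w_n\rightharpoonup0$ in $\mathcal D$, with $\sigma_nw_n\in L^2$. Assume that $w_n$ satisfies (4) with data $\sigma_n,F_n$ for all $\varphi\in\mathcal V(\mathbb R^3\setminus\overline B)$, and that $F_n\to0$ in $L^2(\mathbb R^3\setminus B)$. Then $w_n\to0$ in $X$.*

*(iii) For $v\in X$, the operator $A^\sigma_{M,v}w=S^\sigma_M(v\otimes w+w\otimes v)$ is compact on $X$ and is norm continuous in $\sigma\ge0$.*

We omit $\sigma$ when it is zero. With $u=e+v$, problems (1) and (3) become the same equation in $X$:
$$\mathcal F_M(v):=v-v_M-S_M(v\otimes v)=0,\qquad D\mathcal F_M(v)=I-A_{M,v}.$$
Let $\mathcal R_mh$ be the solution of (4) with $\sigma=c=0$ and right-hand side $\int h\cdot\varphi$, where $h\in L^2(B)$. Then
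$$\mathcal F_{m+\mu}(v)=(I+\mathcal R_m\mu)^{-1}\big(\mathcal F_m(v)+\mathcal R_m(\mu u)\big).\tag{5}$$
This formula extends $\mathcal F_{m+\mu}$ analytically to small $\mu\in L^\infty(B)$ of either sign.

Fix $\ell\in\mathcal V(\mathbb R^3)$ equal to $e$ on $B$. The functional
$$\mathcal J(v)=\int v\cdot(\nu\Delta\ell+\partial_x\ell)+v\otimes v:\nabla\ell$$
is continuous on $X$. Integration by parts shows that it equals the drag for a solution of (1), and $\int mu_1$ for a solution of (3).

**Lemma 2.** *A solution of (3) satisfies $\nu\|\nabla v\|_2^2\le\frac14\int m$, and $\nabla v,\nabla p\in H^l$ for all $l$. If $m$ ranges in a set that is compact in $C^\infty(\overline B)$, the pairs $(m,v)$ with $\mathcal F_m(v)=0$ form a compact set, on which convergence in $X$ implies uniform convergence.*

We normalize the pressure by $p\in L^6$. Then $v$, $p$ and their derivatives vanish at infinity.

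We use the degree for smooth maps whose derivatives have the form identity minus compact [8, 3]. A zero is *nondegenerate* if the derivative $I-A$ is invertible there. Its *index* is $(-1)^n$, where $n$ is the total algebraic multiplicity of the eigenvalues of $A$ in $(1,\infty)$. A *block* is a compact, relatively open subset of the zero set. Each block has an integer degree, with two properties:

- If all zeros in the block are nondegenerate, the degree is the sum of their indices.
- The two end slices of a block of a smooth homotopy have the same degree.

## 3. Multiplicity result for the porous problem

**Theorem 2.** *Let $N\ge2$. There are an axisymmetric friction coefficient $m$ and $\nu_0>0$ such that, for $\nu\le\nu_0$, the restriction of $\mathcal F_m$ to $X_G$ has a block $\Sigma$ of degree $1$ containing blocks $\Sigma_1,\dots,\Sigma_N$ of degree $1$ whose images under $\mathcal J$ are pairwise disjoint.*

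We first prove estimates that are uniform in $\nu$. We then design the screens, compute the sensitivity of the streamlines, and conclude by a fixed point procedure.

### 3.1. Preliminaries

For an axisymmetric solution of (3) with $u_1>0$, set
$$s=\frac{u_r}{u_1},\qquad V=-pe+se_r,\qquad H=p+\frac{|u|^2-1}{2},\qquad f=\nu\Delta u.$$
Incompressibility gives $(u\cdot\nabla u)_1=-u_1^2\operatorname{div}(se_r)$ and $(u\cdot\nabla u)_r=u_1^2(\partial_xs-s^2/r)$. Hence (3) yields
$$\left\{\begin{aligned}\operatorname{div}V&=\frac m{u_1}+(u_1^{-2}-1)\partial_xp-\frac{f_1}{u_1^2},\\ \operatorname{curl}V&=\Big(\frac{s^2}r-\frac{ms}{u_1}-(u_1^{-2}-1)\partial_rp+\frac{f_r}{u_1^2}\Big)e_\perp.\end{aligned}\right.\tag{6}$$
For $V\in L^6$ with $\nabla V\in W$, the Sobolev and Calderón–Zygmund inequalities give
$$\|V\|_\infty+\|\nabla V\|_W\le C\big(\|\operatorname{div}V\|_W+\|\operatorname{curl}V\|_W\big).\tag{7}$$
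We have $|s|/r\le|\nabla V|$, so the terms of (6) containing $s^2/r$ or $\nabla p$ can be absorbed when $u-e$ is small. Thus there is a universal $\varepsilon_0\in(0,1/4]$ such that $\|u-e\|_\infty\le\varepsilon_0$ implies
$$\|V\|_\infty+\|\nabla V\|_W\le C(\|m\|_W+\|f\|_W).\tag{8}$$
We call a solution *nearly uniform* if it is axisymmetric and $\|u-e\|_\infty\le\varepsilon_0$.

**Lemma 3.** *Fix $B$ and $x_0\in\mathbb R$. Let $m\le1$ be an axisymmetric friction coefficient supported in $B\cap\{x>x_0+1,\ r>1/2\}$, and let $\eta\in(0,1]$. If $\nu$ is small enough, depending only on $B$, $x_0$, $\eta$ and a bound for $\|m\|_{C^1}$, every nearly uniform solution satisfies*
$$\|f\|_W+\sup_{x=x_0}|H|\le\eta,\qquad\|u-e\|_\infty+\|\nabla V\|_W\le C(\|m\|_\infty+\eta),$$
*where $C$ depends only on $B$ and $x_0$.*

*Proof.* We take $\nu\le1$. Constants $C'$ may also depend on the bound for $\|m\|_{C^1}$, but not on $\nu$.

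• *Step 1: a barrier.* Let $\mathcal L=u\cdot\nabla-\nu\Delta$. Choose $\chi\in C_c^\infty((x_0,\infty);[0,1])$ such that $\chi(x)=1$ on $B\cap\{x>x_0+1\}$. Define $\Xi(x)$ by $\Xi(-\infty)=0$ and
$$\Xi'(x)=\nu^{-1}\int_x^\infty e^{(x-x')/(2\nu)}\chi(x')\,dx'.$$
Then $\Xi'\ge0$ and $\Xi'/2-\nu\Xi''=\chi$. As $u_1\ge1/2$,
$$\mathcal L\Xi\ge\chi,\qquad0\le\Xi\le C,\qquad\Xi(x_0)\le4\nu.\tag{9}$$

• *Step 2: the viscous force is small.* Write $\omega=\operatorname{curl}u=r\zeta e_\perp$. Then
$$u\cdot\nabla\zeta-\nu\Big(\Delta+\frac2r\partial_r\Big)\zeta+m\zeta=\frac{u_1\partial_rm-u_r\partial_xm}{r}.\tag{10}$$
The right-hand side is bounded by $C'\chi$. The operator in parentheses is the Laplacian of $\mathbb R\times\mathbb R^4$, where $\zeta$ is smooth and vanishes at infinity. The maximum principle gives $|\zeta|\le C'\Xi\le C'$.

The stream function $\psi=\int_0^ru_1r'\,dr'$ satisfies
$$r^2/4\le\psi\le r^2,\qquad u\cdot\nabla\psi=0,\qquad\Delta\psi=2u_1-r^2\zeta.$$
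We multiply (10) by $\psi\zeta$ and integrate over $\mathbb R^3$. This is allowed because $\omega\in H^1$ implies $\zeta,r\zeta,r\nabla\zeta\in L^2$. The convective term vanishes, and
$$-\int\psi\zeta\Delta\zeta=\int\Big(\psi|\nabla\zeta|^2+\tfrac12r^2\zeta^3-u_1\zeta^2\Big),\qquad-\int\frac2r\psi\zeta\,\partial_r\zeta=\int u_1\zeta^2.$$
Consequently, by Lemma 2,
$$\nu\int\psi|\nabla\zeta|^2\le C'+\nu\|\zeta\|_\infty\|\omega\|_2^2\le C'.$$
Since $\|\Delta u\|_2^2=\|\nabla\omega\|_2^2=\int r^2|\nabla\zeta|^2$, we obtain $\|\nabla\omega\|_2^2\le C'/\nu$ and $\|f\|_2^2\le C'\nu$.

Next, apply the planar inequality $\|g\|_{L^2}\le C\|\nabla g\|_{L^1}$ to $g=r|\omega|^4$ in the variables $(x,r)$. It gives
$$\int_{\mathbb R^3}r|\omega|^8\le C\Big(\int_{\mathbb R^3}|\omega|^3|\nabla\omega|\Big)^2\le C\|\nabla\omega\|_2^8.$$
As $|\omega|\le C'r$, we get $\|\nabla u\|_9^9\le C\|\omega\|_9^9\le C'\nu^{-4}$. The field $f$ is the Leray projection of $u\cdot\nabla u+mu$, so $\|f\|_9^9\le C'\nu^{-4}$. By interpolation,
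$$\|f\|_{10/3}^{10/3}\le(\|f\|_2^2)^{17/21}(\|f\|_9^9)^{4/21}\le C'\nu^{1/21}.$$
Thus $\|f\|_W\to0$ uniformly as $\nu\to0$. By (8), we may assume $|H|\le C$.

• *Step 3: the head pressure.* From $\nabla H=u\times\omega+f-mu$ we deduce
$$u\cdot\nabla H=u\cdot f-m|u|^2,\qquad\mathcal LH=-\nu|\omega|^2-m|u|^2+\nu u\cdot\nabla m.\tag{11}$$
The maximum principle gives $H\le C'\nu\Xi$.

Since $u\perp\omega$ and $|u|\ge1/2$, we have $|\omega|^2\le12|\nabla H|^2+12|f|^2+3m^2$. Hence
$$\mathcal Le^{-12H}=12e^{-12H}\big(-\mathcal LH-12\nu|\nabla H|^2\big)\le(C\|m\|_\infty+C'\nu)\chi+C\nu|f|^2.$$
The function $Z=e^{-12H}-1-(C\|m\|_\infty+C'\nu)\Xi$ therefore satisfies $\mathcal LZ\le C\nu|f|^2$. For $t>0$, the set $E_t=\{Z>t\}$ is bounded. When we test with $(Z-t)_+$, the drift disappears and $\nu$ cancels. We get
$$\|(Z-t)_+\|_6\le C\big\||f|^2\big\|_{L^{6/5}(E_t)}\le C\|f\|_W^2\min(1,|E_t|^{7/30}).$$
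So $|E_{t'}|\le C\|f\|_W^{12}(t'-t)^{-6}\min(1,|E_t|^{7/5})$ for $t'>t$. As $7/5>1$, Stampacchia's iteration [22, Lemme 4.1] gives $Z\le C\|f\|_W^2$. Using $-12H\le e^{-12H}-1$, we conclude that
$$|H|\le(C\|m\|_\infty+C'\nu)\Xi+C\|f\|_W^2.$$
The lemma now follows from (8), (9) and $u_1^2(1+s^2)=1+2H-2p$. ∎

### 3.2. Design of the screens

Let $I=[1,2]$. The screens will lie near the plane $x=\xi_1(r):=-L$ and the cone $x=\xi_2(r):=r$, for $r\in I$. For a bounded function $q$ on $I$, let $[q]_i$ be the measure $q(|y|)\,dy$ carried by the surface $x=\xi_i(r)$.

By a *source* we mean a sum of such measures, or a bounded axisymmetric function with compact support in $\{r\in I\}$. For a source $a$ and $\rho\in I$, set
$$\|a\|_*=\sup_y\int|a|\,dx,\qquad\mathcal Na=\frac{z}{4\pi|z|^3}*a,\qquad\mathcal K_{\alpha,\beta}a(\rho)=\int_\alpha^\beta(\mathcal Na)_r(x,\rho)\,dx.$$
We write $\mathcal Ka(\rho)=\mathcal K_{-L,\rho}a(\rho)$. This is the linearized displacement of a streamline between the two screens.

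**Lemma 4.** *The function $\mathcal Ka$ is continuous on $I$, and the following hold with a universal $C$.*

*(i) $|\mathcal K_{\alpha,\beta}a|\le C\|a\|_*\min(1,|\beta-\alpha|^{1/2})$.*

*(ii) If $a$ is supported in $|x-\xi_i(r)|\le\kappa$, then $\big|\mathcal Ka-\mathcal K[\int a\,dx]_i\big|\le C\|a\|_*\kappa^{1/2}$.*

*(iii) If $b\in C_c^\infty((1,2))$ is nonnegative and nonzero, then $\mathcal K[b]_2>0$ on $I$ for $L$ large.*

*Proof.* Let $|y|=\rho$. A unit mass at $(\tilde x,\tilde y)$ contributes to $\mathcal K_{\alpha,\beta}a(\rho)$ at most $C\min(\varrho^{-1},|\beta-\alpha|\varrho^{-2})$, where $\varrho=|y-\tilde y|$. This is also bounded by $C|\beta-\alpha|^{1/2}\varrho^{-3/2}$. Since $\varrho^{-3/2}$ is locally integrable in $\mathbb R^2$, we get (i), and continuity follows by uniform integrability. Moving $\tilde x$ amounts to moving both endpoints, which gives (ii).

The number $2\pi\rho\,\mathcal K_{-\infty,\rho}a(\rho)$ is the flux of $\mathcal Na$ through the lateral side of the half-cylinder $\{x<\rho,\ r<\rho\}$. Let $\varpi\in(0,2\pi)$ be the solid angle under which a unit mass sees the end disc. By Gauss's theorem, its lateral flux is $1-\varpi/4\pi$ if it lies inside the half-cylinder, and $\varpi/4\pi$ if $\tilde x>\rho$. Every point of the cone with $|\tilde y|\ne\rho$ is in one of these two positions. So $\mathcal K_{-\infty,\rho}[b]_2(\rho)$ is positive and continuous on $I$. Finally, $\mathcal K_{-\infty,-L}[b]_2\to0$ uniformly as $L\to\infty$. ∎

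Fix such a $b$ and such an $L\ge2$. After multiplying $b$ by a constant, we have $D:=\mathcal K[b]_2\ge10$ on $I$. Set $P=N\max D$ and $c_j=j-(N+1)/2$ for $1\le j\le N$.

The mean of a $P$-periodic function of $\theta$ is denoted by $\langle\cdot\rangle$. We choose smooth $P$-periodic functions $\gamma_1,\gamma_2\ge0$ such that, modulo $P$:

- $\gamma_1$ is supported in $[-1,1]$, and $\langle\gamma_1\rangle=1$;
- $\gamma_2$ is supported in $[-4,4]$, and equals $1$ on $[-3,3]$.

Let $b_1\in C_c^\infty((1,2))$ equal $1$ on the support of $b$, and put
$$q_1=\tfrac12b_1^2\langle(\gamma_1-1)^2\rangle,\qquad q_2=\tfrac12b^2\langle\gamma_2^2\rangle\sum_jc_j^2,\qquad D_0=\mathcal K([q_1]_1+[q_2]_2).$$
Choose smooth functions $t_j$ on $I$ with
$$|t_j-D_0-c_jD|\le1/4.\tag{12}$$
At each point, their mutual distances modulo $P$ exceed $9$. The patterns of the two screens are
$$g_1(r,\theta)=b_1(r)(\gamma_1(\theta)-1),\qquad g_2(r,\theta)=b(r)\sum_jc_j\gamma_2(\theta-t_j(r)).$$
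Since $\sum c_j=0$ and the bumps in $g_2$ are disjoint,
$$\langle g_i\rangle=0,\qquad\langle g_i^2\rangle=2q_i,\qquad\langle g_2(r,\cdot+t)\,g_1(r,\cdot)\rangle=c_jb(r)\ \text{ if }|t-t_j(r)|\le2.\tag{13}$$

Let $h\in C_c^\infty((-1,1))$ be nonnegative with integral $1$. For a thickness $\kappa\in(0,1/2)$, put $h_i(x,r)=\kappa^{-1}h((x-\xi_i(r))/\kappa)$. For $\tau\in[0,1]$, set
$$g^\tau(x,r,\theta)=h_1g_1+\tau h_2g_2,\qquad a_j^\tau=h_2\big((1-\tau)c_jb+(1-\tau^2)q_2\big).$$
The parameter $\tau$ switches off the second pattern, and $a_j^\tau$ replaces its mean effect. The sensitivity analysis will lead to the following fixed point problem for a bounded source $a$:
$$a(x,r)=a_j^\tau(x,r)+\int_{-\infty}^x\big\langle g^\tau\big(x,r,\cdot+\mathcal K_{x',x}a(r)\big)\,g^\tau(x',r,\cdot)\big\rangle\,dx'.\tag{14}$$

**Lemma 5.** *For $\kappa$ small enough, the following holds for all $j$ and $\tau$. If $a$ solves (14), and if $\tau=0$ or $\max_I|\mathcal Ka-t_j|\le1$, then*
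$$\max_I|\mathcal Ka-t_j|\le\frac12,\qquad\Big|\int_{\mathbb R^3}a-\int_{\mathbb R^2}(q_1+q_2+c_jb)\,dy\Big|\le\frac14\int_{\mathbb R^2}b\,dy.$$

*Proof.* By (14), $\|a\|_*$ is bounded independently of $\kappa$. Write $a=a_1+a_2$, with $a_i$ supported in the $i$-th screen.

By Lemma 4(i), $\mathcal K_{x',x}a=O(\kappa^{1/2})$ when $x'$ and $x$ lie in the same screen. When $x'$ lies in the first screen and $x$ in the second, $\mathcal K_{x',x}a=\mathcal Ka+O(\kappa^{1/2})$. Using (13) and $\iint_{x'<x}h(x)h(x')=1/2$, we find
$$\int a_1\,dx=q_1+O(\kappa^{1/2}),$$
$$\int a_2\,dx=\int a_j^\tau\,dx+\tau c_jb+\tau^2q_2+O(\kappa^{1/2})=q_2+c_jb+O(\kappa^{1/2}).$$
Lemma 4(i) and (ii) give $\mathcal Ka=D_0+c_jD+O(\kappa^{1/2})$. In view of (12), both claims follow. ∎

We fix such a $\kappa$ from now on.

### 3.3. Transport and sensitivity of the streamlines

Let $x_0=-L-3$. Choose an axisymmetric friction coefficient $\bar m$ supported in $\{x>x_0+1,\ r>1/2\}$, such that $\bar m\ge1+\sup|g^1|$ on $\{-L-1\le x\le3,\ r\in I\}$. Let $B$ contain its support.

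We first describe the part of the flow due to $\bar m$. Set
$$\dot V=-\dot pe+\dot se_r=\mathcal N\bar m,\qquad d=\dot p+\int_{x_0}^x\bar m\,dx'.$$
Let $\ddot V=-\ddot pe+\ddot se_r\in L^6$, with $\nabla\ddot V\in W$, solve
$$\operatorname{div}\ddot V=\bar md+2d\,\partial_x\dot p,\qquad\operatorname{curl}\ddot V=\big(\dot s^2/r-\bar m\dot s-2d\,\partial_r\dot p\big)e_\perp.\tag{15}$$
The right-hand sides are smooth and belong to $W$, and the second one is divergence free. So $\ddot V$ exists, is unique, and is smooth. Define
$$\dot R=\int_{x_0}^x\dot s\,dx',\qquad\ddot R=\int_{x_0}^x(\ddot s-\dot s\,\partial_r\dot R)\,dx',\qquad\Phi_\delta=\frac{r-\delta\dot R-\delta^2\ddot R}{\delta^2},$$
and
$$m_{\delta,\tau,j}=\delta\bar m+\delta\,g^\tau(x,r,\Phi_\delta)+\delta^2a_j^\tau.\tag{16}$$
For small $\delta$, this is a friction coefficient bounded by $C\delta\le1$. Let $\nu(\delta)$ be a threshold given by Lemma 3 for $\eta=\delta^3$, valid for all the coefficients $\lambda m_{\delta,\tau,j}$ with $\lambda,\tau\in[0,1]$.

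**Proposition 1.** *Fix $j$. Along a sequence $\delta\to0$, let $\tau_\delta\to\tau$, and let $u$ be a nearly uniform solution for $m=m_{\delta,\tau_\delta,j}$ and some $\nu\le\nu(\delta)$. Then there is a solution $a$ of (14) such that, along a subsequence,*
$$\frac{V-\delta\dot V-\delta^2\ddot V}{\delta^2}\to\mathcal Na\ \text{ locally uniformly},\qquad\frac1{\delta^2}\int m(1-u_1)\to\int(\bar md+a-a_j^\tau).$$

*Proof.* Write $g_\delta=g^{\tau_\delta}(x,r,\Phi_\delta)$ and $d_\delta=(1-u_1)/\delta$. By Lemma 3, $d_\delta$ is uniformly bounded, $\|\nabla V\|_W\le C\delta$ and $\|f\|_W\le\delta^3$.

• *Step 1: first order.* By (6), $\operatorname{div}V-m$ and $\operatorname{curl}V$ are $O(\delta^2)$ in $W$. Let $\tilde g$ be the primitive of $g^{\tau_\delta}$ in $\theta$ with zero mean, and put $V_o=\delta^3\tilde g(x,r,\Phi_\delta)e_r$. Then
$$\operatorname{div}V_o=\delta g_\delta-\delta^2g_\delta\,\partial_r\dot R+O(\delta^3),\qquad\operatorname{curl}V_o=-\delta^2g_\delta\dot s\,e_\perp+O(\delta^3),\tag{17}$$
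with supports in $B$. By (7), the field
$$U_\delta=\delta^{-2}(V-\delta\dot V-V_o)$$
is bounded in $L^6\cap L^\infty$, and its gradient is bounded in $W$. Along a subsequence, $U_\delta\to U$ locally uniformly and $\nabla U_\delta\rightharpoonup\nabla U$ in $W$.

In particular, $V/\delta\to\dot V$ uniformly and $s/(\delta r)\to\dot s/r$ in $W$. As $V_o$ has no axial component, we also have $\nabla p/\delta\to\nabla\dot p$ strongly in $W$.

• *Step 2: transport to the reference configuration.* Let $R(x,\rho)$ solve $\partial_xR=s(x,R)$ with $R(x_0,\rho)=\rho$. Let $T$ be the axisymmetric diffeomorphism $(x,\rho)\mapsto(x,R(x,\rho))$ of $\mathbb R^3$. It sends the lines parallel to the axis onto the streamlines, and $T-\mathrm{id}=O(\delta)$ locally. Differentiating $\psi(x,R)=\psi(x_0,\rho)$ gives
$$\det\nabla T=\frac{u_1(x_0,\rho)}{u_1\circ T}=1+O(\delta).$$
Therefore a bounded sequence in $L^\infty$ and its transport by $T$ have the same weak-$*$ limits.

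By the definition of $\dot R$ and $\ddot R$,
$$\delta^2\partial_x(\Phi_\delta\circ T)=\big[s-\delta\dot s-\delta^2\ddot s-\delta(s-\delta\dot s)\partial_r\dot R-\delta^2s\,\partial_r\ddot R\big]\circ T.$$
Since $s=\delta\dot s+\delta^2(U_\delta)_r+O(\delta^3)$, we obtain, locally uniformly in $\{\rho>0\}$,
$$\Phi_\delta\circ T=\frac\rho{\delta^2}+\Theta+o(1),\qquad\Theta(x,\rho)=\int_{x_0}^x(U_r-\ddot s)(x',\rho)\,dx'.\tag{18}$$

The first identity in (11) becomes
$$\partial_x(H\circ T)=-m\circ T+O(\delta^2)+O(|f\circ T|),$$
and $|H|\le\delta^3$ on $\{x=x_0\}$. Moreover, $1-u_1=p-H+O(\delta^2)$. Together with (18), this gives
$$d_\delta\circ T=d+\int_{x_0}^xg^\tau\Big(x',\rho,\frac\rho{\delta^2}+\Theta(x',\rho)\Big)dx'+o(1)\quad\text{in }L^2_{\rm loc},$$
while
$$g_\delta\circ T=g^\tau\Big(x,\rho,\frac\rho{\delta^2}+\Theta(x,\rho)\Big)+o(1)\quad\text{uniformly}.$$
A continuous function of $(x,\rho,\theta)$ that is periodic in $\theta$, evaluated at $\theta=\rho/\delta^2$, converges weakly to its mean. Hence
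$$g_\delta\rightharpoonup0,\qquad d_\delta\rightharpoonup d,\qquad g_\delta d_\delta\rightharpoonup a-a_j^\tau,\tag{19}$$
where $a$ is defined by the right-hand side of (14), with $\Theta(x,r)-\Theta(x',r)$ in place of $\mathcal K_{x',x}a(r)$.

• *Step 3: second order.* From (6), (16), (17) and Step 1, we have, up to terms tending to zero in $L^2_{\rm loc}$,
$$\begin{aligned}\operatorname{div}U_\delta&=a_j^\tau+(\bar m+g_\delta)d_\delta+2d_\delta\,\partial_x\dot p+g_\delta\,\partial_r\dot R,\\ e_\perp\cdot\operatorname{curl}U_\delta&=\dot s^2/r-\bar m\dot s-2d_\delta\,\partial_r\dot p.\end{aligned}$$
By (19) and (15), the field $U-\ddot V\in L^6$ has divergence $a$ and no curl. So $U-\ddot V=\mathcal Na$, which is the first limit in the statement. It also gives $\Theta(x,r)-\Theta(x',r)=\mathcal K_{x',x}a(r)$, so $a$ solves (14). The second limit follows from (19). ∎

### 3.4. Fixed point procedure and proof of Theorem 2

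For a nearly uniform solution, define
$$t[u](\rho)=\delta^{-2}\int_{-L}^\rho(s-\delta\dot s-\delta^2\ddot s)(x,\rho)\,dx,\qquad\rho\in I.$$
Set $Q_j=\int_{\mathbb R^3}\bar md+\int_{\mathbb R^2}(q_1+q_2+c_jb)\,dy$. We can fix $\delta$ so small that the following hold for all $\nu\le\nu_0:=\nu(\delta)$, all $j$ and all $\lambda,\tau\in[0,1]$.

**(a)** Every nearly uniform solution for $\lambda m_{\delta,\tau,j}$ satisfies $\|u-e\|_\infty\le\varepsilon_0/2$.

**(b)** Let $u$ be a nearly uniform solution for $m_{\delta,\tau,j}$. If $\tau=0$ or $\max_I|t[u]-t_j|\le1$, then $\max_I|t[u]-t_j|\le3/4$.

**(c)** If $\tau=1$ and the hypotheses of (b) hold, then
$$\Big|\delta^{-2}\int m_{\delta,1,j}(1-u_1)-Q_j\Big|\le\frac13\int_{\mathbb R^2}b\,dy.$$

Indeed, (a) follows from Lemma 3. If (b) or (c) failed along a sequence $\delta\to0$, Proposition 1 would give a solution $a$ of (14) with $t[u]\to\mathcal Ka$ uniformly, and $a$ would contradict Lemma 5.

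For $m=0$, the only solution is $v=0$ by Lemma 2, and its index is $1$. By (a) and Lemma 2, the nearly uniform solutions form a block along the homotopy $\lambda\mapsto\lambda m_{\delta,\tau,j}$. So they have degree $1$ for every $m_{\delta,\tau,j}$.

By (b), those with $\max_I|t[u]-t_j|\le1$ form a block along the homotopy $\tau\mapsto m_{\delta,\tau,j}$. At $\tau=0$, this block contains all the nearly uniform solutions. Its slice $\Sigma_j$ at $\tau=1$ therefore has degree $1$.

The coefficient $m=m_{\delta,1,j}$ does not depend on $j$, because $a_j^1=0$. Let $\Sigma$ be its block of nearly uniform solutions. Since $Q_{j+1}-Q_j=\int b\,dy$, property (c) shows that the sets $\mathcal J(\Sigma_j)$ are pairwise disjoint. ∎

## 4. Adjoint method and nondegeneracy

From now on, $\nu\le\nu_0$ is fixed.

**Proposition 2.** *There is an axisymmetric friction coefficient supported in $B$ whose map $\mathcal F$, restricted to $X_G$, has $N$ nondegenerate zeros of index $1$ with different values of $\mathcal J$, and $N-1$ nondegenerate zeros of index $-1$.*

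*Proof.* Let $m$ and $\Sigma$ be given by Theorem 2. We perturb $m$ by axisymmetric functions $\mu\in C_c^\infty(O)$, where $O=\{|x|+r<1\}\subset B$. By (5), the derivative of $(v,\mu)\mapsto\mathcal F_{m+\mu}(v)$ at a point of $\Sigma\times\{0\}$ is
$$(\varphi,\mu)\mapsto\varphi-A_{m,v}\varphi+\mathcal R_m(\mu u).\tag{20}$$

• *Step 1: the map (20) is onto.* Its range is closed and has finite codimension. Let $\Lambda\in X_G^*$ annihilate it. By Lemma 1(i) and the Riesz theorem, there is an axisymmetric *adjoint state* $w\in\mathcal D$ such that $\Lambda(S_mF)=\int F:\nabla w$ for all $G$-equivariant $F\in L^2$.

Any axisymmetric $\varphi\in\mathcal V(\mathbb R^3)$ can be written as $S_mF$, and inserting it in (20) gives
$$\int\nu\nabla\varphi:\nabla w+(u\cdot\nabla\varphi+\varphi\cdot\nabla u+m\varphi)\cdot w=0.$$
By averaging over $G$, this holds for all $\varphi\in\mathcal V(\mathbb R^3)$. Hence $w$ is smooth and
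$$-\nu\Delta w-u\cdot\nabla w+(\nabla u)^\top w+mw+\nabla\pi=0,\qquad\operatorname{div}w=0.\tag{21}$$

Varying $\mu$ gives $\int\mu\,u\cdot w=0$, so $u\cdot w=0$ in $O$. For the stream function $\psi_w=\int_0^rw_1r'\,dr'$, this reads $\partial_r\psi_w=s\,\partial_x\psi_w$. Since $|s|<1$, the characteristic through any point of $O$ reaches the axis without leaving $O$. On the axis $\psi_w=0$, so $w=0$ in $O$.

We now use unique continuation for the Stokes system with locally bounded terms of orders zero and one: a solution in a connected open set whose velocity vanishes on an open subset has zero velocity [21, 19]. Applied to (21), it gives $w=0$. Then $\Lambda\circ S_m=0$, and $\Lambda=\Lambda\circ A_{m,v}=0$.

• *Step 2: Sard's theorem.* Surjectivity is an open condition, $\Sigma$ is compact, and each $\mu$ is a difference of nonnegative ones. So there are finitely many $\mu_i\ge0$ such that (20) is onto at every point of $\Sigma$ with $\mu$ restricted to $\sum\alpha_i\mu_i$.

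Near $\Sigma\times\{0\}$, the zeros $(v,\alpha)$ then form a smooth manifold, whose dimension is the number of parameters. By Sard's theorem, its projection on $\alpha$ has arbitrarily small regular values with all $\alpha_i>0$. For such a value, $m+\mu$ is a friction coefficient, and its zeros near $\Sigma$ are nondegenerate.

By Lemma 2, for small $\alpha$ the blocks $\Sigma$ and $\Sigma_j$ continue along the segment from $m$ to $m+\mu$, inside arbitrarily small neighbourhoods of themselves. Their degrees remain equal to $1$. So there is a zero of index $1$ near each $\Sigma_j$, and these zeros have different values of $\mathcal J$. The indices of all zeros near $\Sigma$ add up to $1$, so at least $N-1$ of them equal $-1$. ∎

## 5. From the porous medium to a rigid body

### 5.1. Construction of the body

The next result is a version of the classical Brinkman limit [1, 7]. We include the proof because we need a connected body and convergence in operator norm.

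**Proposition 3.** *Let $m$ be an axisymmetric friction coefficient supported in $B$, and let $k\ge2$. There are $G_k$-invariant bodies $K_n\subset B$, diffeomorphic to a closed ball, such that*
$$\|v_{K_n}-v_m\|_X+\|S_{K_n}-S_m\|_{Y\to X}\to0.$$

*Proof.* • *Step 1: small balls.* Let $\mathcal C$ be an open fundamental wedge of $G_k$, and let $\varepsilon=1/n$. Take the cubes of a grid of side $\varepsilon$ that lie in $\mathcal C\cap B$ and at whose centre $m>0$, together with their images under $G_k$. At each centre $z_i$, place the closed ball $B_i$ of radius
$$\rho_i=\frac{m(z_i)\varepsilon^3}{6\pi\nu}.$$
Fix $\varphi\in\mathcal V(\mathbb R^3)$, and a smooth cut-off $\chi$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. With $\varrho=|z-z_i|$, set
$$U_i=\operatorname{curl}\big(\chi(\varrho/\varepsilon)\,\beta_i(\varrho)\,\varphi(z_i)\times(z-z_i)\big),$$
where $\beta_i=\frac{3\rho_i}{4\varrho}-\frac{\rho_i^3}{4\varrho^3}$ for $\varrho\ge\rho_i$, and $\beta_i=\frac12$ otherwise.

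For $\varrho<\varepsilon/4$, this is the Stokes flow of a ball moving with velocity $\varphi(z_i)$. Let $\Pi_i$ be its pressure for unit viscosity, multiplied by $\chi(\varrho/\varepsilon)$. Outside $B_i$, the field $f_i=-\Delta U_i+\nabla\Pi_i$ is uniformly bounded and supported in $\{\varepsilon/4\le\varrho\le\varepsilon/2\}$. Stokes' formula gives $\int f_i=-6\pi\rho_i\varphi(z_i)$. Hence $\nu\sum f_i\rightharpoonup-m\varphi$ in $L^2$.

The Poincaré lemma provides $\Psi_i$ with $\operatorname{curl}\Psi_i=\varphi-\varphi(z_i)$ and $|\nabla^l\Psi_i|\le C\varrho^{2-l}$ for $l\le2$. The field
$$\varphi_n=\varphi-\sum_iU_i-\sum_i\operatorname{curl}\big(\chi(\varrho/(4\rho_i))\Psi_i\big)$$
is divergence free and vanishes on the balls. The last sum tends to zero in $H^1$. Since $|\nabla U_i|\le C\rho_i\varrho^{-2}$ outside $B_i$, we have $\sum\|\nabla U_i\|_{5/3}^{5/3}\le C\sum\rho_i^{4/3}\le C\varepsilon$. Thus
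$$\varphi_n\to\varphi\quad\text{in }W^{1,5/3}\cap L^2.\tag{22}$$
Let $u_n\rightharpoonup u$ in $H^1_{\rm loc}$ be divergence-free fields vanishing on the balls. Then $\int\nabla u_n:\nabla U_i=\int u_n\cdot f_i$, so
$$\nu\int\nabla u_n:\nabla\varphi_n\to\int\nu\nabla u:\nabla\varphi+mu\cdot\varphi.\tag{23}$$

• *Step 2: joining the balls.* Join the origin to each ball of $\mathcal C$ by a simple polygonal arc running in $\mathcal C\cap B$. We choose the arcs to meet one another only at the origin, and to meet the balls only at their endpoints, radially. Add their images under $G_k$, and call $\Gamma_n$ the union of all the balls and arcs.

Let $B'$ be a ball containing $\overline B$ and the support of $\varphi$. Segments have zero capacity, so $\varphi_n\in H_0^1(B'\setminus\Gamma_n)$. The domain $B'\setminus\Gamma_n$ has the cone property, since finitely many segments block only finitely many great circles of directions. In a bounded domain with this property, $\mathcal V$ is dense in the divergence-free fields of $H^1_0$ [13, Sections III.3 and III.4.1]. After changing $\varphi_n$ by at most $1/n$ in $H^1$, we may therefore assume $\varphi_n\in\mathcal V(B'\setminus\Gamma_n)$. This preserves (22) and (23).

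We do this for a sequence $(\varphi^l)$ that is dense in $\mathcal V(B')$, for the $H^1$ norm, for every ball $B'$. Starting from a small ball at the origin, push a thin finger along each arc in $\mathcal C$, and inflate its tip around the corresponding $B_i$. Repeat this by symmetry. The result is a smooth $G_k$-invariant neighbourhood $K_n\subset B$ of $\Gamma_n$, diffeomorphic to a closed ball. We take it so thin that it misses the supports of $\varphi_n^1,\dots,\varphi_n^n$.

• *Step 3: convergence.* Let $F_n\rightharpoonup F$ in $Y$, and set
$$w_n=cv_{K_n}+S_{K_n}F_n,\qquad w_n'=cv_m+S_mF_n.$$
Both sequences are bounded in $\mathcal D$. Test the equation of $w_n$ with $\varphi_n^l$. We use (23) with $u_n=w_n+ce$, and (22) with the bound on $F_n$ in $L^{5/2}$. This shows that every weak limit of $w_n$ solves (4) for $m$ and $F$.

So $w_n-w_n'\rightharpoonup0$ in $\mathcal D$. This difference solves the homogeneous equation outside $\overline B$, and Lemma 1(ii) gives $w_n-w_n'\to0$ in $X$. Since $Y$ is reflexive, the proposition follows. ∎

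### 5.2. Proof of Theorem 1

Let $m$ be the coefficient of Proposition 2, and let $v$ be one of its $2N-1$ zeros.

• *Step 1: choice of the symmetry.* The compact operator $A_{m,v}$ commutes with $G$. The sum of its generalized eigenspaces in $X$ for the eigenvalues in $[1,\infty)$ is finite-dimensional and $G$-invariant. It therefore involves only finitely many angular frequencies. If $k$ exceeds all of them, its elements in $X_k$ belong to $X_G$. Then $v$ is nondegenerate in $X_k$, with the same index as in $X_G$. We fix one $k$ that works for all $2N-1$ zeros.

• *Step 2: implicit function theorem.* By Proposition 3, $\mathcal F_{K_n}\to\mathcal F_m$ in $C^1$ on bounded subsets of $X_k$. For large $n$, the map
$$\tilde v\mapsto\tilde v-(I-A_{m,v})^{-1}\mathcal F_{K_n}(\tilde v)$$
is a contraction of a small ball around $v$. Its fixed point $v_n$ tends to $v$, and is a nondegenerate zero of $\mathcal F_{K_n}$ in $X_k$ with the same index.

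Take $K=K_n$ with $n$ large. We obtain $2N-1$ different solutions of (1). By continuity of $\mathcal J$, the $N$ solutions of index $1$ have different drags.

• *Step 3: instability.* Let $v_n$ have index $-1$, and write $A^\sigma=A^\sigma_{K,v_n}$, acting on $X_k$. If $w=\lambda A^\sigma w$ with $\sigma>0$ and $\lambda\in[0,1]$, then
$$\sigma\|w\|_2^2+\nu\|\nabla w\|_2^2\le2\|v_n\|_4\|w\|_4\|\nabla w\|_2\le C\|w\|_2^{1/4}\|\nabla w\|_2^{7/4}.$$
For large $\sigma$ this forces $w=0$, so $I-A^\sigma$ has index $1$. At $\sigma=0$ the index is $-1$. By Lemma 1(iii), $I-A^\sigma$ has a nonzero kernel for some $\sigma>0$. An element of this kernel solves (2).

Finally, if $R_B$ is the radius of $B$, the change of variables $z\mapsto z/R_B$ places $K$ in the unit ball and divides $\nu$ by $R_B$. The theorem holds with $\nu_N=\nu_0/R_B$. ∎

## 6. Appendix

### 6.1. Two inequalities

Set $|g|_{-1}=\|\hat g/|\xi|\|_2$. The first inequality is the whole-space form of one used in [12]:
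$$\|w\|_4\le C|\partial_xw|_{-1}^{1/4}\|\nabla w\|_2^{3/4},\qquad w\in\mathcal D.\tag{24}$$
Indeed, for $\lambda>0$ the set $\{|\xi|+\lambda|\xi_1|/|\xi|<t\}$ has measure at most $Ct^4/\lambda$. A Fourier multiplier in weak $L^4$ maps $L^2$ into $L^4$ [17, Theorem 1.11]. So $\|w\|_4\le C\lambda^{-1/4}(\|\nabla w\|_2+\lambda|\partial_xw|_{-1})$, and we optimize in $\lambda$.

Let $\chi\in C_c^\infty(2B;[0,1])$ equal $1$ near $\overline B$. Let $\mathcal B$ be the Bogovskii right inverse of the divergence in $2B\setminus\overline B$ [13, Section III.3]. For a divergence-free $\varphi$, put $E\varphi=\chi\varphi-\mathcal B(\nabla\chi\cdot\varphi)$. Then $\|E\varphi\|_{H^1}\le C\|\nabla\varphi\|_2$ on $\mathcal D$, and $I-E$ maps $\mathcal V(\mathbb R^3)$ into $\mathcal V(\mathbb R^3\setminus\overline B)$.

Suppose that $w\in\mathcal D$, with $\sigma w\in L^2$, satisfies (4) outside $\overline B$. For $\varphi\in\mathcal V(\mathbb R^3)$,
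$$\int(\sigma+\partial_x)w\cdot\varphi=\int(\sigma+\partial_x)w\cdot E\varphi+\int(F-\nu\nabla w):\nabla(\varphi-E\varphi).$$
As $(\sigma+\partial_x)w$ is divergence free and $|\sigma+i\xi_1|\ge\max(\sigma,|\xi_1|)$, we get the second inequality:
$$|\sigma w|_{-1}+|\partial_xw|_{-1}\le C\big(\|\nabla w\|_2+\|F\|_{L^2(\mathbb R^3\setminus B)}\big).\tag{25}$$
In particular, every term of (4) is continuous with respect to $\varphi\in\mathcal D$. By Plancherel's theorem, the pairing of $\partial_xw$ with $w$ is zero.

### 6.2. Proof of Lemma 1

(i) We may test (4) with $w+c\ell$. This gives
$$\sigma\|w\|_2^2+\nu\|\nabla w\|_2^2+\int m|w+ce|^2=\int F:\nabla(w+c\ell)-c\int(\nu\nabla w:\nabla\ell+\partial_xw\cdot\ell).\tag{26}$$
Uniqueness and the bound in $\mathcal D$ follow. The same identity for Galerkin approximations gives existence. The bound in $X$ follows from (24), (25) and $\mathcal D\subset L^6$.

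(ii) By Rellich's theorem, $Ew_n\to0$ in $L^2\cap L^5$. The field $\tilde w_n=w_n-Ew_n$ satisfies $\nabla\tilde w_n=(1-\chi)\nabla w_n+o(1)$ in $L^2$. Testing with $\tilde w_n$, we find
$$\sigma_n\|w_n\|_2^2+\nu\int(1-\chi)|\nabla w_n|^2=\int F_n:\nabla\tilde w_n+\int(\sigma_n+\partial_x)w_n\cdot Ew_n+o(1)\to0.$$
So $\tilde w_n\to0$ in $\mathcal D$. By (25), $|\partial_x\tilde w_n|_{-1}$ is bounded, and (24) gives $\tilde w_n\to0$ in $X$.

(iii) By (i) and density, we may assume that $v$ has compact support, and we enlarge $B$ to contain it. Let $\sigma_n\to\sigma$ and $w_n\rightharpoonup0$ in $X$. By uniqueness, $A^{\sigma_n}_{M,v}w_n\rightharpoonup0$ in $\mathcal D$, and (ii) gives convergence in $X$. This proves compactness.

For fixed $F$, uniqueness gives $S_M^{\sigma_n}F\rightharpoonup S_M^\sigma F$. The convergence is strong in $\mathcal D$ by (26), and then in $X$ by (24) and (25). Together, these two facts show that $(A^{\sigma_n}_{M,v}-A^\sigma_{M,v})w_n\to0$ for every weakly convergent sequence $w_n$. Since $X$ is reflexive, this is norm continuity. ∎

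### 6.3. Proof of Lemma 2

For $v\in\mathcal D\cap L^4$, a cut-off argument gives $\int v\otimes v:\nabla v=0$. Testing with $v$, we obtain
$$\nu\|\nabla v\|_2^2=-\int m(v+e)\cdot v\le\frac14\int m.\tag{27}$$
The field $\nu\Delta v$ is the Leray projection of $\partial_xv+v\cdot\nabla v+mu\in L^2+L^{3/2}$. Hence $\nabla v\in(L^6+L^3)\cap L^2\subset L^3$. Then $v\cdot\nabla v\in L^2$, so $\nabla v\in H^1$ and $v\in L^\infty$. Differentiating the equation gives $\nabla v,\nabla p\in H^l$ for all $l$, with bounds that are uniform on the given set of coefficients.

Let $\mathcal F_{m_n}(v_n)=0$ and $m_n\to m$. By (24), (25) and (27), $\|v_n\|_4\le C(1+\|v_n\|_4^2)^{1/4}$. So a subsequence converges weakly in $\mathcal D\cap L^4$ to a zero $v$ of $\mathcal F_m$. The identity in (27) makes the convergence strong in $\mathcal D$, and then (24) and (25) make it strong in $X$. The uniform bound on $\|\nabla v_n\|_\infty$ gives uniform convergence. ∎
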